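# Spin Diffusion in a 2-D Heisenberg Paramagnet Near Full Polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the spin transport coefficients of the classical square-lattice Heisenberg paramagnet diverge as the polarization $P$ tends to 1. Starting from the deterministic equations of motion, we prove that the spin correlation functions follow magnon kinetic theory for any fixed number of collision times. We then take the hydrodynamic limit of that theory. In this order of limits, the longitudinal and transverse diffusion coefficients and the Leggett–Rice quality factor all diverge as $(1-P)^{-2}$, with finite, nonzero amplitudes given by exact formulas. The exponent 2 replaces the value $3.0\pm0.3$ fitted to simulations. The numerical observation $\operatorname{Im}D^+\approx P$ is also derived.

## 1. INTRODUCTION

In the Leggett–Rice description [1] of a polarized exchange system, a longitudinal spin modulation of wave vector $q$ relaxes as $e^{-D_\parallel q^2t}$. A transverse one evolves as $e^{-D^+q^2t}$, with
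$$D^+=\frac{D_\perp}{1-i\mu M}.\tag{1}$$
Here $D_\perp$ is real and $\mu M$ is the quality factor.

Cowan, Mullin and co-workers (CM) [2] estimated these coefficients for spin 1/2 by a moments method. They found divergences in $1-P^2$ with exponent $1/2$ for $D_\parallel$ and $1$ for the transverse coefficients. Ragan, Grunwald and Glenz (RGG) [3] simulated classical spins on the square lattice and fitted an exponent $3.0\pm0.3$. Simulations of chains later gave $2.3\pm0.1$ [4].

Near $P=1$ the system is a gas of magnons with Dyson's interaction [5], and such gases are usually treated with a Boltzmann equation [6]. Deriving that equation from the dynamics is difficult. The closest theorem we know is that of Lukkarinen and Spohn [7], who obtained the damping of the equilibrium field correlation for the lattice nonlinear Schrödinger equation in dimension $d\ge4$, for a sufficiently small fraction of a collision time. A recent fermionic version [8] has the same two restrictions. Deng and Hani [9] reach long kinetic times for the continuum equation in $d\ge3$. The problem of RGG requires $d=2$, many collision times, and density as well as field correlations.

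We use their model on the infinite lattice $\mathbb Z^2$, with unit spacing and exchange frequency. Unit vectors obey
$$\dot{\mathbf S}_r=\sum_{|r'-r|=1}\mathbf S_r\times\mathbf S_{r'}.\tag{2}$$
Initially they are independent, with weight $e^{S^z/\epsilon}$, where $\epsilon=T/B$. Then $P=\coth(1/\epsilon)-\epsilon$, so $\epsilon=1-P$ up to an exponentially small term.

Let $G^z_q(t)$ and $G^+_q(t)$ be the connected correlations $\langle S_q(t)S_q^*(0)\rangle$ of $S^z$ and of $S^+=S^x+iS^y$, normalized to 1 at $t=0$. With $j_r=(\mathbf S_r\times\mathbf S_{r+e_x})^z$, the current correlation is $\Psi(t)=\sum_r\langle j_r(t)j_0(0)\rangle/\operatorname{Var}S^z$. The coefficients measured at time $t$ are
$$D_\parallel(t)=\int_0^t\Psi(u)\,du,\qquad D^+(q,t)=-\frac{\ln G_q^+(t)}{\omega(q)\,t},\tag{3}$$
where $\omega(q)=2\sum_{\alpha=x,y}(1-\cos q_\alpha)\approx q^2$ and the logarithm is continuous in $t$. Equation (1) then defines $D_\perp$ and $\mu M$.

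Put $t=\tau\epsilon^{-2}$. We shall prove that
$$\begin{gathered}\lim_{\tau\to\infty}\lim_{P\to1}(1-P)^2D_\parallel=D_*,\\ \lim_{q\to0}\lim_{P\to1}(1-P)^2D_\perp=\lim_{q\to0}\lim_{P\to1}(1-P)^2\mu M=1/\Gamma ,\end{gathered}\tag{4}$$
the second line for every $\tau>0$. The constants $D_*,\Gamma\in(0,\infty)$ are given in Sec. 3.

## 2. THE KINETIC LIMIT

Momentum integrals are averages over the Brillouin zone, $v=\nabla\omega$, and $\langle u\rangle=1+|u|$. For a collision write $k_{1,2}=K/2\pm p$, $k_{3,4}=K/2\pm p'$ and $c_\alpha=\cos(K_\alpha/2)$. Set $\Delta\varphi=\varphi(k_1)+\varphi(k_2)-\varphi(k_3)-\varphi(k_4)$ and $\Omega=\Delta\omega$. The vertex
$$V=\sum_\alpha\big[c_\alpha(\cos p_\alpha+\cos p'_\alpha)-2\cos p_\alpha\cos p'_\alpha\big]\tag{5}$$
is a trigonometric polynomial in the $k_j$. Define
$$\begin{aligned}\nu(k_1)&=2\int_0^\infty du\int dk_2\,dk_3\,V^2e^{iu\Omega},\\ (\mathcal C\varphi)(k_1)&=4\pi\int dk_2\,dk_3\,V^2\delta(\Omega)\,\Delta\varphi .\end{aligned}\tag{6}$$
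Here $2\pi\delta(\Omega)=\int du\,e^{iu\Omega}$. By Lemma 1 below, this is a positive measure whose mass is bounded uniformly in $k_1$. Hence $\operatorname{Re}\nu\ge0$, $\mathcal C$ is bounded on $L^2$, and $\langle\varphi,\mathcal C\varphi\rangle=\pi\int V^2\delta(\Omega)|\Delta\varphi|^2\ge0$. Finally let $\omega_\epsilon=\theta\omega+\epsilon^2/2$, with $\theta=1-\epsilon-\epsilon^2/8$.

**Theorem 1.** *Fix any $\tau_0<\infty$ and $Q\in\mathbb R^2$. As $\epsilon\to0$, uniformly for $0\le\tau=\epsilon^2t\le\tau_0$:*

*(a) $G_q^+(t)-e^{-it\omega_\epsilon(q)-\tau\nu(q)}\to0$, uniformly in $q$;*

*(b) $G^z_{\epsilon^2Q}(t)\to\langle1,e^{-\tau(iQ\cdot v+\mathcal C)}1\rangle$;*

*(c) $\Psi(t)\to\langle v_x,e^{-\tau\mathcal C}v_x\rangle$.*

As a check, $V=-\Omega/4$ at $k_1=0$, so $\nu(0)=-i/2$. The exponent in (a) then vanishes at $q=0$, as spin conservation demands.

The procedure is to build a trial solution of the Liouville equation in which damped magnons branch but never recombine, and to bound its error by unitarity. Unitarity and a subdivision of time are used in this way in Refs. [7,10], and long histories are pruned in Ref. [11]. The replacement of recombination by damping is modeled on Ref. [12], which treats a stochastic equation. A particular difficulty of the square lattice is that magnon pairs with total momentum near $(\pi,\pi)$ bind [13]. They are treated without perturbation theory in Lemma 4.

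We set $\bar t=\tau_0\epsilon^{-2}$, $\ell=\ln(1/\epsilon)$ and $N=\lceil\ell^{2/3}\rceil$. We write $X\prec Y$ for $X\le\epsilon^{-o(1)}Y$, so that $(N\ell)^{CN}\prec1$. *Small* means $O(\epsilon^c)$ for some $c>0$.

### Magnon variables

Use the Holstein–Primakoff coordinates $S^z=1-|z|^2$ and $S^+=z\sqrt{2-|z|^2}$. Equation (2) becomes $i\dot z=\partial H/\partial\bar z$, with $H=-\sum_{\rm bonds}\mathbf S\cdot\mathbf S'$. The variables $a_r=z_r/\sqrt\epsilon$ are independent standard complex Gaussians, conditioned on $|z_r|^2\le2$.

To remove the conditioning, multiply $\mathbf S(z)$ by a smooth radial cutoff equal to 1 for $|z|\le1$ and to 0 for $|z|\ge1.2$. The new vector field is bounded, Lipschitz and of finite range. Each bond term is divergence free and conserves $|z|^2+|z'|^2$, so the unconditioned Gaussian measure is stationary.

In both models, Picard iteration bounds the influence over a distance $R\ge C\bar t$ by $e^{-R}$. By stationarity and bounded speed, the probability that $|z_r|$ exceeds 1 for some $|r|\le\epsilon^{-3}$ before time $\bar t$ is at most $e^{-c/\epsilon}$. Coupling the initial data, we see that the correlation functions of the two models differ by $o(1)$. We use the Gaussian model from now on.

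Complete the local polynomials in the inner product $\sum_re^{-iq\cdot r}\operatorname{Cov}(\bar F,F'_r)$, where $F'_r$ is a translate of $F'$. The dynamics acts on this space as a unitary group $U(t)=e^{tL}$. Wick ordering identifies it with a Fock space at total momentum $q$. Each factor $a$ or $\bar a$ is a *particle* of sign $\sigma=+$ or $-$, with energy $\sigma\omega_\epsilon(k)$.

Up to a constant, the bond energy divided by $\epsilon$ is
$$|a-a'|^2+\epsilon\Big[\tfrac12\operatorname{Re}(\bar aa')(|a|^2+|a'|^2)-|a|^2|a'|^2\Big]+\cdots .$$
The bracket sums to $\frac12\int V\bar a_1\bar a_2a_3a_4$. Wick ordering the expansion through degree six changes $\omega$ to $\omega_\epsilon$ and $V$ to $V_\epsilon=V+O(\epsilon)$, and gives
$$L=L_0+\epsilon(A_+-A_+^*+A_0)+\epsilon^2L_6+\mathcal R .\tag{7}$$
The terms are as follows.

- $L_0=-iE$, where $E$ is the sum of the particle energies.
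- $A_+$ replaces one particle by three on a bond: $a_1\mapsto-i\int V_\epsilon\,{:}\bar a_2a_3a_4{:}$, and the conjugate rule for $\bar a$.
- $A_0=\sum_{i<j}A_0^{ij}$ scatters two particles on a bond. On a pair of equal sign $\sigma$ and total momentum $K$ it is $-2i\sigma\hat V_K$, where $\hat V_K$ has kernel $V_\epsilon(p,p')$ and bounded rank. On a pair of opposite signs the two contractions cancel, so $A_0^{ij}=0$.
- Each term of $L_6$ is a normal-ordered product of six operators on a bond. It therefore creates at least three particles or annihilates at least three.

On states with at most $n$ particles, $\|\mathcal R\|\le C\epsilon^3n^C$. Each bond term $\mathcal R_b$ obeys such a bound by Taylor's theorem. It is antisymmetric and kills functions independent of the bond. Thus $\mathcal R_b=\Theta_b\mathcal R_b\Theta_b$, where $\Theta_b$ projects onto states with a particle on $b$. Since $\sum_b\Theta_b$ is at most four times the number of occupied sites, Cauchy–Schwarz gives the bound in $L^2$. Applying it to normalized sums of translates gives it at each $q$.

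### Free propagation

For a pair of total momentum $K$, put $K'=K-(\pi,\pi)$ if the signs are equal and $K'=K$ otherwise, reduced modulo $2\pi$. At $K'=0$ the pair energy is independent of the relative momentum.

**Lemma 1.** *There is $n_0$ such that, for integrals over relative momenta at any fixed total momentum and with any signs,*
$$\Big|\int\phi\,e^{-iuE}\Big|\le C\|\phi\|_{C^{n_0}}\times\begin{cases}\prod_\alpha\langle uK'_\alpha\rangle^{-1/2}&\text{for two particles,}\\ \langle u\rangle^{-6/5}&\text{for three.}\end{cases}$$

*Proof.* Expand $\phi$ in a Fourier series, so that the two axes decouple. Shift the momenta of the negative particles by $\pi$, and rescale $u$. For one axis, the pair integral is a Bessel function $J_n(2u\cos(K/2))$ up to a phase. Now $|J_n(x)|\le C_n\langle x\rangle^{-1/2}$, and its leading asymptotic form has error at most $C_n|x|^{-3/2}$, with $C_n$ polynomial in $n$. This proves the first bound.

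For three particles we also integrate over $K$, with the extra phase $u\cos(K-k)$. Let $u\ge1$. The region $|\cos(K/2)|<u^{-1/5}$ contributes $O(u^{-3/5})$. Elsewhere the asymptotic form gives an amplitude of size and variation $O(u^{-2/5})$, with phases $u[\cos(K-k)\pm2\cos(K/2)]$. The derivatives of the bracket of orders 2 to 5 have no common zero, so van der Corput's lemma supplies a factor $u^{-1/5}$, uniformly in $k$. Each axis thus gives $u^{-3/5}$. ∎

We need three consequences. First, majorize an indicator function by a Fejér kernel. For every $y$, the shell $|E-y|\le2\epsilon^2$ then has measure at most
$$\begin{gathered}C\epsilon^2\ \text{ (three particles)},\qquad\epsilon^2\varrho(K)\ \text{ (two particles)},\\ \varrho(K)=C\ell\prod_\alpha(|K'_\alpha|+\epsilon^2)^{-1/2}.\end{gathered}\tag{8}$$
Note that $\int\varrho^2\prec1$.

Second, suppose three specified particles of $g(u)$ lie on a bond. Expanding the square and using Lemma 1 gives a smoothing estimate of Kato's type [14]:
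$$\Big\|\int e^{-uL_0}g(u)\,du\Big\|^2\le C\int\|g(u)\|^2du.\tag{9}$$

Third, let $g(u)$ have at most $CN$ particles. Suppose $\|\int e^{-uL_0}g\,du\|\le bs_0$ over every interval of length at most $s_0$. On such states $\|U(u)-e^{uL_0}\|\prec\epsilon|u|$, by (7). For $s\ge s_0$, subdividing an interval of length at most $s$ therefore gives
$$\Big\|\int U(-u)g(u)\,du\Big\|\prec s\,\big(b+\epsilon s_0\sup\|g\|\big).\tag{10}$$

### The trial solution

Up to constant factors and errors of norm $O(\epsilon)$, the observable in (a) is $\hat a(q)$. Those in (b) and (c) are $\int dk\,\varphi(k)\,{:}\overline{\hat a(k)}\hat a(k+q){:}$ with $q=\epsilon^2Q$. In (b) we have $\varphi=1$, and in (c) we have $\varphi=v_x$ and $Q=0$.

In the *transverse case* (a), let $f_0(t)=e^{-it\omega_\epsilon(q)-\tau\nu(q)}\hat a(q)$. In the *longitudinal cases* (b) and (c), let $f_0(t)$ be the two-particle state above, with $\varphi=\varphi(\tau,k)$ any fixed trigonometric polynomial in $k$ and in $\tau$, of period $2\tau_0$ in $\tau$. Constants may depend on $\varphi$, which is chosen at the end.

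Define $\tilde\nu$ by inserting $(1-u/R)_+$ in the first line of (6). Take $R$ to be a sufficiently low power of $1/\epsilon$. Then $\operatorname{Re}\tilde\nu\ge0$, the difference $\tilde\nu-\nu$ is uniformly small, and $\|\tilde\nu\|_{C^{n_0}}^{n_0}\le C\epsilon^{-1/5}$. Let $\mathcal V$ be the sum over particles of $\tilde\nu(k)$, conjugated for negative particles. On $f_0$, let $\mathcal V$ instead mean $\nu(q)$ in the transverse case and $\varphi\mapsto\mathcal C\varphi$ in the longitudinal cases.

We call each action of $A_+$ a *branching*, and the three new particles its *children*. For a longitudinal $f_0$, all four particles of $A_+f_0$ count as children. Put $\kappa=\epsilon^{0.95}$. Let $\chi$ be the indicator that every pair of children has $|K'|\ge\kappa$, and let $A$ be $A_+$ with $\chi$ inserted.

The trial solution is $f=\sum_{m=0}^{2N}f_m$, where
$$\dot f_m=(L_0-\epsilon^2\mathcal V)f_m+\epsilon Af_{m-1},\qquad f_m(0)=0\quad(m\ge1).\tag{11}$$
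We divide $[0,\bar t]$ into $N_w=\lceil e^{\sqrt\ell}\rceil\prec1$ equal *windows*. At the end of each window we reset $f_m$ to zero for $m>N$.

Iterating (11) writes $f_m$ as a symmetrized sum of *histories*: ordered sequences of branchings, integrated over their times. The number of histories and all symmetrization factors are at most $N^{CN}\prec1$. The resets impose only that at most $N$ branchings precede the start $t_*$ of the current window.

By Duhamel's formula, including the damping in (9) costs a factor $CN$ in norm. The cutoff $\chi$ commutes with the propagation. So we may apply (9) at each branching. If each branching time is restricted to an interval, and $l$ of these intervals have length at most $u$, then
$$\|\text{history}\|\prec(\epsilon^2u)^{l/2}.\tag{12}$$
In particular $\|f\|\prec1$, and $\|f_{2N}\|\prec N_w^{-N/2}$ is smaller than any power of $\epsilon$. Within a window we also have
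$$\|f(t+u)-e^{uL_0}f(t)\|\prec\epsilon\sqrt u .\tag{13}$$

### Contact estimates

For a history with $m$ branchings, let $E_0,\dots,E_m$ be the successive total energies, taking $E_0=0$ in the longitudinal cases. Its time integral is
$$\frac{e^{\epsilon^2t}}{2\pi}\int d\xi\,e^{-i\xi t}\prod_{j=0}^m\frac{i}{\xi+i\epsilon^2-z_j},\qquad z_j=E_j+O(N\epsilon^2),\quad\operatorname{Im}z_j\le0 .$$
For $m>N$ it is a sum of products of two such integrals, one on each side of $t_*$.

Each factor is bounded by $CN/(|\xi-E_j|+\epsilon^2)$. In this bound we may restrict to $|\xi|\le CN$ at a cost $(CN)^{m+1}$. Now use
$$\frac1{|x|+\epsilon^2}\le C\int_{|y|\le C'N}\frac{dy}{|y|+\epsilon^2}\,\epsilon^{-2}\,\mathbf 1(|x-y|\le\epsilon^2)$$
and integrate over $\xi$. The modulus of the history is then bounded by a superposition, of total weight $\prec1$, of functions
$$\Phi=\prod_{j=1}^mY_j,\qquad Y_j=\epsilon^{-1}\chi_j\,\mathbf 1\big(|E_j-E_{j-1}-y_j|\le2\epsilon^2\big).\tag{14}$$
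Each $Y_j$ depends only on the momenta at its own branching. By (8), $\int Y_j^2\le C$ at fixed parent momentum, so $\|\Phi\|\prec1$.

Let $I_{ij}$ and $I_{ijl}$ integrate over the relative momenta of the indicated final particles, with their total momentum and all other momenta fixed. The part of a state $F$ in which $i,j$ lie on a bond has norm at most $C\|I_{ij}|F|\|$, and similarly for triples.

**Lemma 2.** *For $m\ge1$:*

*(i) $\|I_{ij}\Phi\|\prec\epsilon$;*

*(ii) $\|\mathbf 1(|K'_{ij}|<\kappa_1)I_{ij}\Phi\|\prec\epsilon(\kappa_1/\kappa)^{1/2}$ for $\kappa_1<\kappa$;*

*(iii) $\|I_{ijl}\Phi\|\prec\epsilon^2$, unless $i,j,l$ are children of one branching.*

*Proof.* Branchings later than the births of all the indicated particles can be integrated out, at a cost $C$ each. So we may assume $\Phi=Y\Phi'$, where the last branching $Y$ produces $i$. Call its parent $0$.

If $Y$ also produces $j$, then (8) gives $I_{ij}Y\le\epsilon\varrho(K_{ij})\mathbf 1(|K'_{ij}|\ge\kappa)$. This proves (i) and (ii) in that case.

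Otherwise, call the other two children $b,c$. The integral $I_{ij}$ is an integral over $k_0$ at fixed $K_{0j}$, $k_b$ and $k_c$. As a function of $k_0$, the energy change is a constant plus a pair energy with the same $|K'_\alpha|$ as the pair $bc$. Hence $\int Y\,dk_0\le\epsilon\varrho(K_{bc})$, and Cauchy–Schwarz gives
$$|I_{ij}\Phi|^2\le\epsilon\varrho(K_{bc})\int Y\,\Phi'^{\,2}\,dk_0 .$$
Integrating $Y$ over the relative momentum of $b,c$ gives a second factor $\epsilon\varrho(K_{bc})$. Therefore
$$\|I_{ij}\Phi\|^2\le\epsilon^2\|\Phi'\|^2\int_{|K'|\ge\kappa}\varrho(K)^2dK,\tag{15}$$
which proves (i). In (ii), $K_{bc}$ is further confined to a disc of radius $\kappa_1$ at fixed $K_{0j}$. One component of $K'_{bc}$ exceeds $\kappa/2$ in modulus, so the integral is $\prec\kappa_1/\kappa$.

For (iii), suppose first that $Y$ produces only $i$ among the three. Treat $jl$ as one particle and apply (15) to $I_{jl}\Phi'$. This gives $\|I_{ijl}\Phi\|\prec\epsilon\|I_{jl}\Phi'\|$.

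Suppose instead that $Y$ produces $i$, $j$ and a third child $c$. Then $I_{ijl}\Phi\le\epsilon\int\varrho(k_0-k_c)\Phi'\,dk_0$, at fixed $K_{0l}$. Minkowski's inequality in $k_c$ gives $\|I_{ijl}\Phi\|\le\epsilon\|\varrho\|_2\|I_{0l}\Phi'\|$. In both cases $\Phi'$ contains a branching, so (i) finishes the proof. ∎

### Recombination

**Lemma 3.** *For $0\le m<2N$, the quantity $\epsilon\int_0^{\bar t}\|A_+^*f_{m+1}-\epsilon\mathcal Vf_m\|\,dt$ is small. The same holds with $A^*$ in place of $A_+^*$.*

*Proof.* Both operators merge three particles, with a bounded kernel. By Lemma 2(iii), triples that are not children of one branching contribute $\prec\epsilon^3\bar t$. On the remaining triples the two operators agree, because $\chi^2=\chi$.

Consider a branching, other than the first, at time $t-u$, whose children merge at time $t$. Take the parent to be positive, with momentum $k_1$; the other sign is conjugate. Compared with the history in which the parent never branches, this produces a factor $\epsilon\,\beta(u,k_1)\,du$, where
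$$\beta=2\int dk_2\,dk_3\,\chi V_\epsilon^2\,e^{iu\theta\Omega}\,e^{\epsilon^2u(\tilde\nu_1-\overline{\tilde\nu_2}-\tilde\nu_3-\tilde\nu_4)} .$$
We claim that $\beta$ differs by a small amount from $\beta_0=2\int V^2e^{iu\Omega}$ in the norm $\int_0^{\bar t}\sup_{k_1}|\cdot|\,du$. There are three steps, each using Lemma 1.

1. The function $1-\chi$ is the sum of three pair indicators, except on a set of measure $O(\kappa^4)$. By the two-particle bound, removing $\chi$ costs at most $C(\epsilon^{-1/5}\bar t^{1/2}\kappa^{3/2}+\bar t\kappa^4)$.
2. By the three-particle bound, removing the last exponential costs at most $C\epsilon^{-1/5}\epsilon^2\bar t^{4/5}$.
3. The remaining difference is at most $C\min(\epsilon\langle u\rangle,\langle u\rangle^{-6/5})$, which has a small integral.

The range $u>t-t_*$ contributes $\prec\langle t-t_*\rangle^{-1/5}$ plus a small term, in units of $\epsilon$. This is small on average over $t$.

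For $u<t-t_*$, summing over the branching and its place in the time ordering reproduces every history of $f_m$ with every choice of a final particle as parent. The only restriction is that this particle was born before $t-u$. By (12), dropping the restriction costs $\prec\epsilon\sqrt u$, and
$$\int_0^{\bar t}\langle u\rangle^{-6/5}\epsilon\sqrt u\,du=O(\epsilon^{2/5}).\tag{16}$$
Since $\int_0^\infty\beta_0\,du=\nu$, these terms give $\epsilon\mathcal Vf_m$ for $m\ge1$, within the stated error.

It remains to merge children of the first branching. In the transverse case this occurs only for $m=0$, and the same calculation gives $\epsilon\nu(q)f_0$.

In the longitudinal cases there is a fourth child, whose momentum we hold fixed. Complementary pairs have values of $|K'|$ that differ by at most $|q|$. So, apart from a set of measure $O(\kappa\epsilon^2)$, the cutoff involves only pairs within the triple, and steps 1–3 apply. If $m\ge1$, the fourth child has branched during the last time $u$, and the term is negligible by (12) and (16).

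If $m=0$, we obtain $\epsilon\int_0^\infty A_+^*e^{uL_0}A_+f_0(t)\,du$, with the operators evaluated at $\epsilon=0$, $q=0$. There
$$A_+f_0=-\tfrac i2\int V\,\Delta\varphi\,{:}\bar a_1\bar a_2a_3a_4{:}\,.\tag{17}$$
The quadratic form of the integral is thus $\int_0^\infty du\int V^2|\Delta\varphi|^2e^{iu\Omega}$. Exchanging $(1,2)$ with $(3,4)$ reverses $\Omega$, so this equals $\langle\varphi,\mathcal C\varphi\rangle$. ∎

### Degenerate pairs

The branchings removed by $\chi$ give a source of norm $\prec\epsilon\kappa$. Since $\epsilon\kappa\bar t$ is of order $\epsilon^{-0.05}$, a cancellation in time is needed.

**Lemma 4.** *The norm $\big\|\epsilon\int_0^tU(-u)(A_+-A)f(u)\,du\big\|$ is small, uniformly for $t\le\bar t$.*

*Proof.* Again write $1-\chi$ as a sum of three pair indicators. The exceptional sets have measure $O(\kappa^4+\kappa\epsilon^2)$ and contribute $\prec\epsilon\bar t(\kappa^2+\epsilon\sqrt\kappa)$, which is small. So it suffices to treat one branching operator $W$ whose children 1, 2 satisfy $|K'_{12}|<\kappa$. Its norm is $O(\kappa)$.

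Let $s=\epsilon^{-1.2}$. Divide $[0,t]$ into $O(\bar t/s)$ intervals $[t_0,t_0+s']$ with $s'\le s$, each inside a window. It is enough to show that
$$\Big\|\int_0^{s'}U(-u)Wf_m(t_0+u)\,du\Big\|\prec s\kappa\,\epsilon^{0.1},\tag{18}$$
with symmetrization understood, since the total is then $\prec\epsilon^{0.05}$.

*Reduction to two bodies.* Put $L'=L_0+\epsilon A_0^{12}$. When $W$ acts on a longitudinal $f_0$, add $\epsilon A_0^{34}$ as well. This evolution conserves $K_{12}$. We replace $U(-u)$ by $e^{-uL'}$, applied before symmetrization. Duhamel's formula gives the following errors in the integrand.

- For $\epsilon A_+$, use (9) and (10) with $s_0=\epsilon^{-2/3}$. The error is $\prec\epsilon s\kappa\,\epsilon^{1/3}$.
- Each term of $A_+^*$, and each omitted term of $A_0$, requires contact of a pair $ij$ not included in $L'$. If $i\in\{1,2\}$, then $I_{ij}$ integrates over a disc of radius $\kappa$, and Cauchy–Schwarz gains a factor $\kappa$. If neither index is 1 or 2, the contact projection commutes with the evolution of the pair 12, and Lemma 2(i) gains a factor $\epsilon$. The error is $\prec\epsilon s\kappa^2$.
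- The last two terms of (7) give $\prec\epsilon^2s\kappa$.

All of these are $\prec\kappa\epsilon^{0.1}$. By (13) we may also replace $f_m(t_0+u)$ by $e^{uL_0}f_m(t_0)$.

We now show that the resulting integral has squared norm $\prec s\kappa^2/\epsilon$, which is (18). We use $|\int_0^{s'}e^{iux}du|^2\le5/(x^2+s^{-2})$.

*Opposite signs.* Here $L'=L_0$. Integrating over the relative momentum of the pair and using (8) gives the bound $Cs\int_{|K'|<\kappa}\varrho\prec s\kappa$. This suffices, because $\kappa>\epsilon$.

*Equal signs, with three children.* The phases of the other particles cancel, so we may fix the parent momentum $k$ and take the parent positive. The integrand is $e^{iuh}w$, where $w\in L^2(dp)$ is the vertex. Expanding (5) and the energies about $K=(\pi,\pi)$ gives
$$h=K'\cdot X-2\epsilon\Pi+O(\kappa^2),\qquad w=w_0+O(\kappa).$$
Here $X_\alpha=2\theta(\cos p_\alpha-\sin k_\alpha)$, and $\Pi$ is the orthogonal projection onto the span of $\cos p_x$ and $\cos p_y$. The vector $w_0$ is proportional to $\sum_\alpha\sin k_\alpha\cos p_\alpha$, so $\Pi w_0=w_0$. The remainders cause a relative error $O(s\kappa^2)=O(\epsilon^{0.7})$ and can be dropped.

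We now use spectral averaging [15]. For any bounded self-adjoint $X_0$ and any $\eta>0$,
$$\int dg\,\Big\langle w_0,\frac{\eta}{(X_0-g\Pi)^2+\eta^2}\,w_0\Big\rangle\le\pi\|w_0\|^2.\tag{19}$$
Indeed, $F(g)=\langle w_0,(X_0-g\Pi-i\eta)^{-1}w_0\rangle$ is bounded and analytic in the upper half plane, where $\operatorname{Im}F\ge\operatorname{Im}g\,|F|^2/\|w_0\|^2$. Thus $|F(iy)|\le\|w_0\|^2/y$, and Poisson's formula with $y\to\infty$ gives (19).

Write $K'=\rho n$ with $|n|=1$. Apply (19) with $X_0=n\cdot X$, $g=2\epsilon/\rho$ and $\eta=1/(\kappa s)$. Since $|d\rho/\rho|\le\kappa\,|dg|/(2\epsilon)$, we obtain
$$\int_0^\kappa\rho\,d\rho\,\Big\langle w_0,\frac1{(\rho X_0-2\epsilon\Pi)^2+s^{-2}}\,w_0\Big\rangle\le\frac{C\kappa}{\epsilon\eta}=\frac{Cs\kappa^2}{\epsilon},$$
uniformly in $k$ and $n$.

*Equal signs, with a longitudinal $f_0$.* We may freeze $\varphi$, and set $q=0$ by shifting the momentum of particle 4, at relative cost $O(\epsilon^2s)$. At fixed $K$, the four-particle amplitude is the kernel of an operator on $L^2(dp)$, and its norm is the Hilbert–Schmidt norm. On such operators $L'$ acts as $i[h_K,\cdot\,]$, with $h_K=\omega_\epsilon(k_1)+\omega_\epsilon(k_2)+2\epsilon\hat V_K$.

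Let $B$ multiply by $\varphi(k_1)+\varphi(k_2)$. By (17), with $V_\epsilon$ in place of $V$, the source is a constant times
$$[B,\hat V_K]=(2\epsilon)^{-1}[B,h_K].$$
The integrand is therefore a total time derivative, and the integral has operator norm at most $C/\epsilon$. Its trace norm is at most $Cs$, because $\hat V_K$ has bounded rank. The squared Hilbert–Schmidt norm is at most the product, $Cs/\epsilon$. Integration over $|K'|<\kappa$ completes the proof. ∎

### Proof of Theorem 1

By Duhamel's formula and unitarity,
$$\|U(t)f(0)-f(t)\|\le\Big\|\int_0^tU(-u)(Lf-\dot f)\,du\Big\|+\sum_{\rm resets}\Big\|\sum_{m>N}f_m\Big\|.\tag{20}$$

We first bound the resets. Let $F_m=2\operatorname{Re}\langle f_m,\mathcal Vf_m\rangle$. Then $F_0\le C$, and $0\le F_m\le C_0m\|f_m\|^2$ for $m\ge1$. By (11) and Lemma 3,
$$\frac d{d\tau}\|f_m\|^2=F_{m-1}-F_m,$$
up to an error whose absolute value has a small integral.

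Let $\zeta(\tau)>1$ solve $\zeta'=-C_0\zeta(\zeta-1)$ with $\zeta(0)=2$, and put $Z=\sum_{m\ge1}\zeta^m\|f_m\|^2$. Summation by parts gives $Z'\le2F_0$ plus an error with a small integral, since $2^{2N}\prec1$. Resets only decrease $Z$. So $Z\le C$, and the last sum in (20) is at most $CN_w\zeta(\tau_0)^{-N/2}$. This tends to zero because $N/\sqrt\ell\to\infty$.

Next, (7) and (11) give
$$\begin{aligned}Lf-\dot f={}&\epsilon Af_{2N}+(\epsilon^2\mathcal V-\epsilon A_+^*)f+\epsilon(A_+-A)f+\mathcal Rf\\&+\epsilon A_0f+\epsilon^2L_6f+\big[(L_0-\epsilon^2\mathcal V)f_0-\dot f_0\big].\end{aligned}$$
The first line makes a small contribution to (20), by the bound on $f_{2N}$, Lemmas 3 and 4, and the bound on $\mathcal R$.

For the $A_0$ term, note that $A_0f_0=0$, and take $\kappa_1=\epsilon^{0.96}$. Pairs with $|K'|<\kappa_1$ contribute $\prec(\kappa_1/\kappa)^{1/2}$, by Lemma 2(ii). The other pairs give a source of norm $\prec\epsilon^2$, by Lemma 2(i), in which the pair lies on a bond. Expanding the square and using the two-particle bound of Lemma 1 shows that (10) applies with $b\prec\epsilon^2(\kappa_1s_0)^{-1/4}$. With $s_0=\epsilon^{-0.98}$, the contribution is small.

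For $L_6$, estimate (9) or its adjoint gives $\|\int e^{-uL_0}L_6e^{uL_0}du\|\prec s_0^{1/2}$ over intervals of length at most $s_0$. Using (13) and (10) with $s_0=\epsilon^{-2/3}$, we find a contribution $\prec\epsilon^{1/3}$.

The final bracket vanishes in the transverse case. In the longitudinal cases it contributes at most
$$\int_0^{\tau_0}\|(\partial_\tau+iQ\cdot v+\mathcal C)\varphi\|\,d\tau+O(\epsilon).$$

All $f_m$ with $m\ge1$ are orthogonal to $f(0)$. Taking the inner product with $f(0)$ therefore proves (a). For (b) and (c), let $\epsilon\to0$ first. Then let $\varphi$ converge in $C^1([0,\tau_0];L^2)$ to the solution of $\partial_\tau\varphi=-(iQ\cdot v+\mathcal C)\varphi$ with initial value $1$ or $v_x$. ∎

## 3. RESULTS AND DISCUSSION

The collision rate $\gamma=2\operatorname{Re}\nu$ vanishes at $k=0$, so it is not obvious that the kinetic equation has a finite diffusion coefficient. It does, because $\gamma$ vanishes no faster than $v^2$.

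**Theorem 2.** *(a) As $q\to0$, $\operatorname{Re}\nu(q)=\Gamma q^2+o(q^2)$, where*
$$\Gamma=2\pi\int dk\,dk'\,(\sin k_x+\sin k'_x)^2\,\delta\big(\omega(k+k')-\omega(k)-\omega(k')\big)\in(0,\infty).\tag{21}$$

*(b) The kernel of $\mathcal C$ is spanned by $1$ and $\omega$. On this kernel the form $\langle\phi,\mathsf D\psi\rangle=\langle v_x\phi,\mathcal C^{-1}v_x\psi\rangle$ is finite and positive definite. In particular,*
$$D_*=\langle1,\mathsf D1\rangle=\int_0^\infty\langle v_x,e^{-\tau\mathcal C}v_x\rangle\,d\tau\in(0,\infty).\tag{22}$$

*(c) As $Q\to0$ with $Q^2\tau=x$ fixed, $\langle1,e^{-\tau(iQ\cdot v+\mathcal C)}1\rangle\to\langle1,e^{-x\mathsf D}1\rangle$.*

*Proof.* (a) From (5),
$$V+\tfrac14\Omega=\sum_\alpha\operatorname{Re}\big[e^{-ik_{3\alpha}}(1-e^{ik_{1\alpha}})(1-e^{ik_{2\alpha}})\big].\tag{23}$$
On the shell $\Omega=0$ we may replace $V$ by this expression. For $k_1=q\to0$ it equals $-\sum_\alpha q_\alpha(\sin k_{3\alpha}+\sin k_{4\alpha})+O(q^2)$. Lemma 1, dominated convergence and the symmetry of the square give the expansion, with $\Gamma$ finite. The points $k'=0$, $\sin k_x\ne0$ are regular points of the shell where the weight is positive, so $\Gamma>0$.

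For $k_1\ne0$, consider the forward collisions $k_3=k_1$. There the average of $V$ over $k_2$ is $-\omega(k_1)/2\ne0$, and the shell is regular whenever $v(k_2)\ne v(k_1)$. Thus $\gamma(k_1)>0$. Since $\gamma$ is continuous, we conclude that
$$\gamma\ge c\,\omega\ge c'\,v^2.\tag{24}$$

(b) We first show that $\mathcal B=\gamma^{-1/2}\mathcal C\gamma^{-1/2}$ is the identity plus a compact operator. A similar decomposition, with a strictly positive rate, is used in Ref. [16].

Consider the term coupling $k_1$ to $k_j$, $j\ne1$. Write one factor $V$ as in (23). Write the other as in (23) or as its image under $(1,2)\leftrightarrow(3,4)$, whichever vanishes at $k_j=0$. By (24), the singular weights then become bounded multipliers.

What remains is a finite sum of integrals over $u$ of operators with bounded kernels. In position space, each of their bilinear forms is a sum over sites of a product of four free waves. Two start from the test functions and two from single sites. Since $\sup_n|J_n(u)|\le C\langle u\rangle^{-1/3}$, the operator norm is at most $C\langle u\rangle^{-4/3}$. The $u$ integral converges in norm and is therefore compact.

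Next suppose $\gamma^{1/2}\psi\in\ker\mathcal B$. We adapt Spohn's argument for collisional invariants [17]. At fixed $K$ and pair energy, the vectors $(\cos p_x,\cos p_y)$ and $(\cos p'_x,\cos p'_y)$ range over one line, and (5) is a nonzero polynomial in their positions on it. So $\Delta\psi=0$ almost everywhere on the regular part of the shell. Differentiating along the shell gives
$$(v(k)-v(k'))\wedge(\nabla\psi(k)-\nabla\psi(k'))=0$$
as distributions on $k,k'\ne0$.

Test this in $k'$ against functions of mean zero whose integrals with $v$ are $e_x$ and $e_y$. The result is $\nabla\psi=\mathsf Mv+b$, with a constant matrix $\mathsf M$ and a constant vector $b$. Substituting back shows that $\mathsf M$ is scalar, and periodicity gives $b=0$. Hence $\psi$ is a combination of $1$ and $\omega$.

For $\phi\in\ker\mathcal C$, the function $\gamma^{-1/2}v_x\phi$ is bounded, by (24). It is odd, and so orthogonal to $\ker\mathcal B$. The Fredholm alternative gives $|\langle v_x\phi,\psi\rangle|^2\le C\langle\psi,\mathcal C\psi\rangle$ for all $\psi$. Thus $v_x\phi=\mathcal C^{1/2}y_\phi$ for a unique $y_\phi\perp\ker\mathcal C$. The form $\langle\phi,\mathsf D\psi\rangle=\langle y_\phi,y_\psi\rangle$ is then finite and positive definite.

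(c) By the symmetry of the square, $\mathsf D$ is unchanged if $v_x$ is replaced by $v_n=n\cdot v$ for a unit vector $n$. Define $y_\phi$ accordingly. Let $Q=\eta n$ and $\mathcal G=i\eta^{-1}v_n+\eta^{-2}\mathcal C$.

Given $\phi\in\ker\mathcal C$, solve $(1+\mathcal G)\phi_\eta=(1+\mathsf D)\phi$, and put $w_\eta=\eta^{-1}\mathcal C^{1/2}\phi_\eta$. Then
$$\|\phi_\eta\|^2+\|w_\eta\|^2=\operatorname{Re}\langle\phi_\eta,(1+\mathsf D)\phi\rangle,\tag{25}$$
so both families are bounded. Any weak limit $(\phi',w)$ as $\eta\to0$ has $\phi'\in\ker\mathcal C$ and $w\perp\ker\mathcal C$. Multiplying the equation by $\eta$ gives $w=-iy_{\phi'}$. Testing it against $\ker\mathcal C$ then gives $\phi'=\phi$.

By (25) the norms converge, so the convergence is strong. Thus $\phi_\eta\to\phi$ and $\mathcal G\phi_\eta\to\mathsf D\phi$ on the two-dimensional kernel. Duhamel's formula for the contractions $e^{-x\mathcal G}$ gives (c). ∎

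We can now read off the transport coefficients. Theorem 1(c) and (22) give the first line of (4). For fixed $q\ne0$ and $\tau>0$, Theorem 1(a) gives
$$\operatorname{Im}D^+=P+O(\epsilon^2),\qquad\operatorname{Re}D^+=\epsilon^2\,\frac{\operatorname{Re}\nu(q)}{\omega(q)}+o(\epsilon^2).$$
By (1), $\mu M=\operatorname{Im}D^+/\operatorname{Re}D^+$ and $D_\perp=|D^+|^2/\operatorname{Re}D^+$. Theorem 2(a) therefore gives the second line of (4). In that order of limits,
$$D_\parallel\simeq\frac{D_*}{(1-P)^2},\qquad D_\perp\simeq\mu M\simeq\frac1{\Gamma(1-P)^2},\qquad\operatorname{Re}D^+\simeq\Gamma(1-P)^2 .\tag{26}$$

These results confirm the observations of RGG that $\operatorname{Im}D^+\approx P$ and that $D_\perp/\mu M$ stays finite. The exponent, however, is 2. A likely reason for their larger value is the choice of variable. Plotted logarithmically against $1-P^2$, the function $(1-P)^{-2}$ has slope $-(1+P)/P$, which equals $-3$ at $P=1/2$ and reaches $-2$ only at $P=1$.

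RGG saw no anisotropy for $P<0.8$ and could not determine $D_\parallel$ accurately at higher polarization. By (26), the ratio $D_\parallel/D_\perp$ tends to the finite, nonzero number $D_*\Gamma$. The unequal exponents found by CM for spin 1/2 thus do not occur for classical spins.

The two assumptions of the moments method that RGG tested can also be examined at high polarization. The limiting current correlation in Theorem 1(c) is a positive mixture of decaying exponentials, so it cannot be Gaussian. This agrees with what was seen in chains [4]. By Theorem 2(c), the hydrodynamic decay of $G^z_q$ is a sum of at most two exponentials, because the exchange energy diffuses along with the magnetization. Its initial slope is $-D_\parallel q^2$.

Finally, our limits take $P\to1$ first. By a diagonal argument, (26) also holds when $\tau\to\infty$ and $q\to0$ sufficiently slowly as $P\to1$. We have not proved that the limit $t\to\infty$ exists at fixed $P<1$, and we make no claim about quantum spins.
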